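\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\wI}{\widetilde I}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
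\newtheorem{defin}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Orbital integrals of invariant differential operators]{Eta invariants and the orbital integrals of invariant differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F72, 22E30, 58J28, 58J35}
\keywords{Orbital integrals, eta invariants, symmetric spaces, nilpotent orbits, wave equation}

\begin{abstract}
We give an explicit formula for the orbital integrals of the heat operator of the Casimir composed with an arbitrary invariant differential operator on a homogeneous vector bundle over a symmetric space. It holds for every conjugacy class, semisimple or not, twisted or not. For a Dirac operator and a semisimple class, these are the orbital integrals which enter the eta invariant, and which were evaluated by Moscovici--Stanton, Bismut and Li. The proof uses the fact that along the compact directions of a Cartan subgroup, the wave equation becomes an elliptic equation.
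\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this article is to evaluate the orbital integrals of the operators $Pe^{-t\cL}$ on a symmetric space $X=G/K$. Here $\cL$ is, up to a constant, half the Casimir operator acting on a homogeneous vector bundle. The invariant differential operator $P$ and the conjugacy class are both arbitrary.

When $P$ is a Dirac operator and the class is semisimple, these orbital integrals are the terms which the trace formula attaches to the eta invariant of a compact quotient of $X$. After work of Millson \cite{Mi} in constant curvature, they were computed by Moscovici and Stanton \cite{MS} using harmonic analysis on $G$. Bismut \cite{B2} recovered their results with the hypoelliptic Laplacian, which he had used in \cite{B1} to treat the case $P=1$. Three extensions have appeared since. Bismut and Shen \cite{BS} allow $P$ to lie in the centre of the enveloping algebra. Liu \cite{Liu} treats $P=1$ for conjugacy classes twisted by an automorphism. Li \cite{Li} treats the Dirac operator for twisted classes, in odd dimension, when the twist preserves the orientation and the spin structure.

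In all these formulas, the class is semisimple, and $P$ is either central or a Dirac operator. We remove both restrictions. As far as we know, the formula for nonsemisimple classes is new even for $P=1$. A different description of orbital integrals, through their expansions in characters, was given by Herb \cite{He} for regular classes, and by Barbasch \cite{Ba} for unipotent classes in real rank one.

Let us describe the result. Up to conjugation, an element of $G$ can be written as $\gamma e^{\xi}$. Here $\gamma=e^ak$ is semisimple, and $\xi$ is nilpotent in the Lie algebra $\fl=\fp(\gamma)\oplus\fk(\gamma)$ of the centralizer of $\gamma$. Let $\mu$ be an invariant measure on the orbit of $\xi$ in $\fl$, and let $2d$ be the dimension of this orbit. To $P$ we attach a distribution $v$ on the Euclidean space $\fp(\gamma)\oplus i\fk(\gamma)$, supported on $i\fk(\gamma)$. It is obtained by taking finitely many derivatives of explicit functions. If $\Delta$ is the Euclidean Laplacian and $\widehat\mu$ is the Fourier transform of $\mu$, Theorem \ref{Tmain} asserts that for a large class of functions $\Phi$,
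\begin{equation}\label{eq:intro}
\Tr^{[\gamma,\mu]}\left[P\Phi(\cL)\right]
=\frac{(-1)^d}{\left|\det(1-\Ad(\gamma))|_{\fl^\perp}\right|^{1/2}}
\left[\Phi^{(d)}(-\Delta/2)\,(\widehat\mu\,v)\right](a).
\end{equation}
For $P=1$ and $\xi=0$, this is the formula of \cite{B1,Liu}. For $P$ of order one, it takes a closed form (Theorem \ref{Tfirst}). This gives the orbital integrals of the eta invariant directly, whereas the deformation of \cite{B2} first produces their convolution with $t^{-1/2}$. Since operators of any order are allowed, we also obtain a convergent expansion for Dirac operators whose square is not the Casimir (Theorem \ref{Tpert}). We do not consider weighted orbital integrals, and we do not repeat the evaluation in terms of characteristic forms given in \cite{B2,Li}.

The proof does not use the formulas quoted above. Its main idea is as follows. On a Cartan subalgebra $\fb\oplus\ft$, with $\fb\subset\fp$ and $\ft\subset\fk$, the Casimir acts on orbital integrals through $\Delta_\fb-\Delta_\ft$. After a Fourier transform in $\fb$, the orbital integrals of the wave kernel therefore solve an \emph{elliptic} equation on an open subset of $\R\times\ft$. They are determined by their Cauchy data, which are local. The same argument applies on the Lie algebra $\fl$, with the same Cauchy data. So the two sides of \eqref{eq:intro} come from functions with the same regular orbital integrals, and a density argument concludes. The descent formulas, the radial part of the Casimir and the density argument go back to Harish-Chandra \cite{HC1,HC2,V}. The shape of \eqref{eq:intro} is modelled on \cite{B1,BS}. The passage from $\fk$ to $i\fk$ is also in the spirit of Flensted-Jensen's reduction to complex groups \cite{FJ}.

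Here is the plan of the article. In Section \ref{sec:set}, we define the orbital integrals. In Section \ref{sec:v}, we construct $v$ and state the main theorem. In Section \ref{sec:odd}, we apply it to operators of order one. In Section \ref{sec:reg}, we compute regular orbital integrals, and in Section \ref{sec:proof}, we prove the main theorem. The proofs of three technical propositions are postponed to Section \ref{sec:est}.

Positive constants are denoted by $c,C$, and their values may change between occurrences.

\section{Invariant operators and orbital integrals}\label{sec:set}

This section fixes the framework. We introduce the group in Subsection \ref{ss:group}, the kernels in Subsection \ref{ss:ker}, and their orbital integrals in Subsection \ref{ss:orb}.

\subsection{A reductive group}\label{ss:group}

Let $G$ be a Lie group whose identity component $G^0$ is real reductive, with Cartan involution $\theta$, Cartan splitting $\fg=\fp\oplus\fk$, and maximal compact subgroup $K^0$. Let $B$ be a symmetric bilinear form on $\fg$, invariant under $G$ and $\theta$, positive on $\fp$ and negative on $\fk$. We assume that there is a closed subgroup $K\subset G$ with identity component $K^0$, whose adjoint action preserves $\fp$ and $\fk$, and such that $(Z,\kappa)\in\fp\times K\mapsto e^Z\kappa\in G$ is a diffeomorphism. We put $\theta(e^Z\kappa)=e^{-Z}\kappa$.

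The number of components of $G$ may be infinite, and we work on one component at a time. The orbital integrals twisted by an automorphism $\sigma$ of $(G^0,\theta,B)$, as in \cite{Liu,Li}, correspond to $G=G^0\rtimes_\sigma\mathbf Z$.

We equip $\fg$ with the scalar product $\langle\cdot,\cdot\rangle=-B(\cdot,\theta\cdot)$. The symbol $\ominus$ denotes orthogonal complements, and $\xi=\xi^\fp+\xi^\fk$. The space $X=G/K$ has nonpositive curvature. Let $x_0$ be its base point, and set
\[
\|g\|=\exp\mathrm{dist}(x_0,gx_0).
\]
If $L\subset G^0$ is a $\theta$-stable connected reductive subgroup, its Haar measure is the product of the Riemannian volume of $L/(L\cap K)$ and of the Haar probability measure of $L\cap K$. This is the normalization of \cite{B1}.

\subsection{Invariant operators and their kernels}\label{ss:ker}

Let $\rho:K\to U(E)$ be a finite dimensional unitary representation. Sections of $G\times_KE$ are maps $s:G\to E$ such that $s(g\kappa)=\rho(\kappa)^{-1}s(g)$. A $G$-invariant operator $T$ on sections is determined by a $K$-equivariant generalized function $\tau_T:\fp\to\End(E)$ such that
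\[
Ts(1)=\int_\fp\tau_T(Z)s(e^Z)\,dx,
\]
where $dx$ is the volume of $X$ in the coordinate $Z\mapsto e^Zx_0$. Put
\begin{equation}\label{eq:fT}
f_T(e^Z\kappa)=\Tr^E\left[\tau_T(Z)\rho(\kappa)\right].
\end{equation}
Then $f_T$ is invariant under conjugation by $K$. An invariant differential operator $P$ is the same as a $K$-invariant element $\sigma_P\in S(\fp)\otimes\End(E)$, through
\begin{equation}\label{eq:symb}
Ps(1)=\sigma_P(\partial_Z)s(e^Z)|_{Z=0}.
\end{equation}

Let $e_i,e_i^*$ be dual bases of $\fg$ with respect to $B$, and let $\varrho$ be the half sum of a system of positive roots of $\fg_\C$. Set
\[
\square=\sum e_i^*e_i+B^*(\varrho,\varrho),\qquad \cL=-\square/2.
\]
By Kostant's strange formula, $\cL$ is the operator $\cL^X_0$ of \cite{B2}. It commutes with every $P$. Since $\square$ is bi-invariant and symmetric, $f_{T\square}=\square f_T$.

Let $\mathcal A$ be the Fr\'echet space of functions
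\begin{equation}\label{eq:Phi}
\Phi(\lambda)=\int_\R\psi(s)\cos\big(s\sqrt{2\lambda}\big)\,ds,
\end{equation}
where $\psi$ is smooth and even, and each derivative of $\psi$ is $O(e^{-N|s|})$ for every $N$. The function $e^{-t\lambda}$ corresponds to $\psi=(2\pi t)^{-1/2}e^{-s^2/2t}$. Differentiation acts continuously on $\mathcal A$, because $-\Phi'$ corresponds to $\int_s^\infty s'\psi(s')ds'$.

Let $\cS(G)$ be the space of smooth functions whose left-invariant derivatives of all orders are $O(\|g\|^{-N})$ for every $N$. The wave operator $\cos(s\sqrt{2\cL})$ propagates at unit speed. By the standard argument of \cite{CGT}, it follows that $\Phi\mapsto f_{P\Phi(\cL)}$ is continuous from $\mathcal A$ into $\cS(G)$.

\subsection{Orbital integrals}\label{ss:orb}

Let
\[
\gamma=e^ak,\qquad a\in\fp,\quad k\in K,\quad\Ad(k)a=a.
\]
Our $k$ is denoted $k^{-1}$ in \cite{B1,B2}. Let $L$ be the identity component of the centralizer of $\gamma$. Its Lie algebra is
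\[
\fl=\ker\ad(a)\cap\ker(1-\Ad(k))=\fp(\gamma)\oplus\fk(\gamma).
\]
Put $\ell=\dim\fl$ and $D_\gamma=|\det(1-\Ad(\gamma))|_{\fl^\perp}|$.

Let $\cO\subset[\fl,\fl]$ be a nilpotent $L$-orbit, of dimension $2d$, and let $\mu$ be a positive invariant measure on $\cO$. If $\cO=\{0\}$, we take the unit Dirac mass. By the theorem of Deligne and Rao \cite{R}, $\mu$ is a Radon measure on $\fl$. As a multiple of the Liouville measure, it is homogeneous:
\begin{equation}\label{eq:hom}
\int\phi(\xi/t)\,d\mu(\xi)=t^d\int\phi\,d\mu,\qquad t>0.
\end{equation}
In particular it is tempered. On $\cO$, we have $B(\xi,\xi)=B(a,\xi)=0$.

\begin{defin}
If $f_T\in\cS(G)$, set
\[
\Tr^{[\gamma,\mu]}[T]=\int_{G^0/L}\int_\cO f_T(g\gamma e^\xi g^{-1})\,d\mu(\xi)\,d\dot g.
\]
\end{defin}

Convergence is shown in Proposition \ref{Pdesc}. For $\cO=\{0\}$, this is the orbital integral $\Tr^{[\gamma]}[T]$ of \cite{B1,B2,Liu}. By the Jordan decomposition, the integral over any $G^0$-conjugacy class in $G$ is of this form.

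\section{A formula for the orbital integrals}\label{sec:v}

In this section, we state our main result. Subsection \ref{ss:desc} transfers functions from $G$ to $\fl$. Subsection \ref{ss:v} applies this transfer to the kernel of $P$, and Subsection \ref{ss:main} contains the formula.

\subsection{Descent to the centralizer}\label{ss:desc}

Let $\fz_0=\ker\ad(a)$, and let $Z_0$ be the corresponding connected group. Write $\fq=\fz_0\ominus\fl=\fq_\fp\oplus\fq_\fk$. Let $\fn$ be the sum of the eigenspaces of $\ad(a)$ with positive eigenvalue, or else the sum of those with negative eigenvalue. Either choice is allowed. We normalize $d\nu$ on $\fn$ so that $\nu\mapsto\nu^\fp$ preserves volumes.

For $w\in\fq_\fp$, let $r(w)$ be the determinant of the endomorphism
\[
y+w'\mapsto\cosh(\ad\,w)y+\frac{\sinh(\ad\,w)}{\ad\,w}w'
\]
of $\fp(\gamma)\oplus\fq_\fp$. This is the Jacobian of normal coordinates along $Lx_0$ in $Z_0x_0$. It is even, and $r(w)\le Ce^{C|w|}$.

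Let $\cU$ be the set of $\xi\in\fl$ such that the spectral radius of $\ad(\xi)$ on $\fg$, and the norm of the component of $\xi$ in the centre of $\fg$, are at most $\epsilon_1$. This is a closed $L$-invariant neighbourhood of the nilpotent cone, on which $B(\xi,\xi)$ is bounded. We take $\epsilon_1>0$ small. In particular, $1-\Ad(\gamma e^\xi)$ is invertible on $\fl^\perp$ for $\xi\in\cU$. Fix a function $\chi$ on $\fl$, supported in the interior of $\cU$ and equal to $1$ on the nilpotent cone, which is a smooth compactly supported function of finitely many invariant polynomials.

For $\nu\in\fn$, $w\in\fq_\fp$ and $\xi\in\cU+\R a$, put
\begin{align*}
\Psi(\nu,w,\xi)&=e^\nu e^wke^\xi e^{-w},\qquad j(\xi)=\frac{e^{\ad\,\xi}-1}{\ad\,\xi},\\
\omega(\xi)&=e^{-\frac12\Tr(\ad\,\xi|_\fn)}\Big[\det\big(1-\Ad(ke^\xi)\big)|_\fq\ \det j(\xi)|_\fl\Big]^{1/2}.
\end{align*}
If $f\in\cS(G)$ is invariant under conjugation by $K^0$, set
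\begin{equation}\label{eq:S}
Sf(\xi)=\omega(\xi)\int_{\fn\times\fq_\fp}f(\Psi(\nu,w,\xi))\,r(w)\,d\nu\,dw.
\end{equation}

\begin{prop}\label{Pest}
For $\epsilon_1$ small enough, the following hold.
\begin{enumerate}
\item If $\xi\in\cU$ and $\lambda\in\{0,1\}$, then $|\nu|+e^{|w|}+|\xi|\le C\|\Psi(\nu,w,\lambda a+\xi)\|^C$.
\item If $\xi\in\cU$ and $\Psi(\nu,w,\xi)\in K$, then $\nu$, $w$ and $\xi^\fp$ vanish.
\item The function $\chi(\xi)Sf(a+\xi)$ lies in the Schwartz space $\cS(\fl)$.
\end{enumerate}
\end{prop}

\begin{proof}
See Subsection \ref{ss:est1}.
\end{proof}

\begin{prop}\label{Pdesc}
Let $\mu'$ be an invariant tempered measure on the $L$-orbit of $\xi\in\cU\cup(a+\cU)$. Assume that $1-\Ad(ke^\xi)$ is invertible on $\fl^\perp$. Then
\begin{multline}\label{eq:desc}
\Big|\det\big(1-\Ad(ke^\xi)\big)|_{\fl^\perp}\det j(\xi)|_\fl\Big|^{1/2}\int_{G^0/L}\int f(gke^{\xi'}g^{-1})\,d\mu'(\xi')\,d\dot g\\
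=\int Sf\,d\mu'.
\end{multline}
Both sides are dominated by $C\sup\|g\|^N|f(g)|$ for some $N$. In particular,
\begin{equation}\label{eq:desc2}
\Tr^{[\gamma,\mu]}[T]=D_\gamma^{-1/2}\int_\cO Sf_T(a+\xi)\,d\mu(\xi).
\end{equation}
\end{prop}

\begin{proof}
Let $N_a=\exp\fn$. We have $G^0=K^0N_aZ_0$, with Haar measure $d\kappa\,dn\,dz$. We also have $Z_0=(Z_0\cap K)\exp(\fq_\fp)L$, with density $r(w)$. By the invariance of $f$, the integral over $G^0/L$ becomes the integral over $g=ne^w$ with respect to $r(w)\,dn\,dw$.

Put $m=e^wke^{\xi'}e^{-w}$. The map $n\mapsto nmn^{-1}m^{-1}$ is a diffeomorphism of $N_a$, with constant Jacobian $|\det(1-\Ad(m))|_\fn|$. Since $\theta\fn$ is dual to $\fn$,
\[
\big|\det(1-\Ad(m))|_{\fn\oplus\theta\fn}\big|^{1/2}=\big|\det(1-\Ad(m))|_\fn\big|\,e^{-\frac12\Tr(\ad\,\xi|_\fn)}.
\]
As $\fl^\perp=\fq\oplus\fn\oplus\theta\fn$, this gives \eqref{eq:desc}. The bound follows from Proposition \ref{Pest} (1). On $a+\cO$, the first factor in \eqref{eq:desc} equals $D_\gamma^{1/2}$.
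\end{proof}

\subsection{The distribution $v$}\label{ss:v}

Let $Y\in\fk(\gamma)$ be small. For $z=(\nu,w,y)\in\fn\times\fq_\fp\times\fp(\gamma)$, write
\begin{equation}\label{eq:polar}
e^\nu e^wke^{y+Y}e^{-w}=e^Z\kappa,\qquad Z\in\fp,\quad\kappa\in K.
\end{equation}
The map $z\mapsto Z$ vanishes at $0$, and its differential there is
\begin{equation}\label{eq:diff}
z\mapsto\nu^\fp+\big(1-\Ad(ke^Y)\big)w+j(Y)y.
\end{equation}
This is invertible. So near $Z=0$, we may view $z$ and $\kappa$ as analytic functions of $Z$. Let $\Jac(z,Y)$ be the Jacobian of $z\mapsto e^Zx_0\in X$. Then
\begin{equation}\label{eq:Jac0}
\Jac(0,Y)=\det\big(1-\Ad(ke^Y)\big)|_{\fq_\fp}\ \det j(Y)|_{\fp(\gamma)}.
\end{equation}

\begin{defin}\label{Dv}
Let $v(Y)$ be the distribution on $\fp(\gamma)$, supported at $0$, given by
\begin{equation}\label{eq:v}
\langle v(Y),\alpha\rangle=\Tr^E\left[\sigma_P(\partial_Z)\left(\frac{\omega(y+Y)\,r(w)}{\Jac(z,Y)}\,\alpha(y)\,\rho(\kappa)\right)\right]_{Z=0}.
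\end{equation}
\end{defin}

This is what \eqref{eq:S} gives for $f=f_P$. Only Taylor coefficients of order at most the order of $P$ occur, and they can be computed from the Campbell--Hausdorff formula.

For $\epsilon>0$, let $\mathcal T_\epsilon=\{Y\in\fk(\gamma)_\C:|\mathrm{Re}\,Y|<\epsilon\}$. Let $\cV$ be the space of $(L\cap K)$-invariant finite sums
\[
\sum_\beta v_\beta(Y)\,\partial^\beta\delta_0(y),
\]
where the $v_\beta$ are holomorphic on $\mathcal T_\epsilon$ and satisfy $|v_\beta(Y)|\le Ce^{C|Y|}$.

\begin{prop}\label{Phol}
For $\epsilon$ small enough, $v$ extends to an element of $\cV$.
\end{prop}

\begin{proof}
See Subsection \ref{ss:est2}.
\end{proof}

We fix such an $\epsilon$, and we decrease $\epsilon_1$ so that $|Y|<\epsilon$ on $\cU\cap\fk(\gamma)$.

\subsection{The main result}\label{ss:main}

We extend $B$ to a complex bilinear form. It is positive on $\fl_i=\fp(\gamma)\oplus i\fk(\gamma)$. Let $\Delta$ be the Laplacian of $\fl_i$. Any $v\in\cV$ defines a distribution of exponential growth on $\fl_i$. Put $p_t(\xi)=(2\pi t)^{-\ell/2}e^{-B(\xi,\xi)/2t}$, and for $\xi\in\fl$, set
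\begin{equation}\label{eq:vt}
v_t(\xi)=\int_{\fk(\gamma)}\big\langle v(iY),\,p_t(\xi-\cdot-iY)\big\rangle\,dY.
\end{equation}
This is the analytic continuation to $\fl$ of $e^{t\Delta/2}v$. There are polynomials $q_\beta$, depending on $t$, such that
\begin{equation}\label{eq:vt2}
v_t(\xi)=e^{-B(\xi,\xi)/2t}\sum_\beta q_\beta(\xi^\fp)\int_{\fk(\gamma)}v_\beta(iY)\,e^{-|Y|^2/2t-i\langle Y,\xi^\fk\rangle/t}\,dY.
\end{equation}
The integrals are Schwartz functions of $\xi^\fk$. Where $B(\xi,\xi)$ is bounded, we have $|\xi^\fp|\le|\xi^\fk|+C$. Therefore
\begin{equation}\label{eq:schw}
\chi(\xi)\,v_t(a+\xi)\in\cS(\fl).
\end{equation}

For $\zeta=y+iY\in\fl_i$, put
\[
\widehat\mu(\zeta)=\int_\cO e^{B(\xi,\zeta)}\,d\mu(\xi).
\]
We read this as a formal power series in $y$. Since $|\xi^\fp|=|\xi^\fk|$ on $\cO$, its coefficients are tempered distributions in $Y$. So $\widehat\mu\,v$ is a well-defined distribution of exponential growth on $\fl_i$. If $\cO=\{0\}$, then $\widehat\mu=1$.

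\begin{thm}\label{Tmain}
Let $P$ be any $G$-invariant differential operator on $G\times_KE$, and let $\gamma,\cO,\mu$ be as in Subsection \ref{ss:orb}. For $t>0$,
\begin{equation}\label{eq:main}
\Tr^{[\gamma,\mu]}\left[Pe^{-t\cL}\right]=D_\gamma^{-1/2}\int_\cO v_t(a+\xi)\,d\mu(\xi).
\end{equation}
For every $\Phi\in\mathcal A$,
\begin{equation}\label{eq:main2}
\Tr^{[\gamma,\mu]}\left[P\Phi(\cL)\right]=(-1)^dD_\gamma^{-1/2}\left[\Phi^{(d)}(-\Delta/2)\,(\widehat\mu\,v)\right](a).
\end{equation}
\end{thm}

\begin{proof}
The proof is given in Sections \ref{sec:reg} and \ref{sec:proof}.
\end{proof}

\section{The odd orbital integrals}\label{sec:odd}

We now draw consequences of Theorem \ref{Tmain} for the operators which occur in eta invariants. Subsection \ref{ss:first} gives a closed formula in order one. Subsection \ref{ss:van} gives a vanishing theorem, and Subsection \ref{ss:pert} treats general operators of Dirac type.

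\subsection{Operators of order one}\label{ss:first}

For $Y\in\mathcal T_\epsilon$, put
\[
\mathcal J_\gamma(Y)=D_\gamma^{-1/2}\left[\frac{\det(1-\Ad(k)e^{\ad\,Y})|_{\fq_\fk}\ \det j(Y)|_{\fk(\gamma)}}{\det(1-\Ad(k)e^{\ad\,Y})|_{\fq_\fp}\ \det j(Y)|_{\fp(\gamma)}}\right]^{1/2},
\]
the square root being positive at $Y=0$. By \eqref{eq:Jac0},
\begin{equation}\label{eq:J}
\mathcal J_\gamma(Y)=D_\gamma^{-1/2}\,\omega(Y)/\Jac(0,Y).
\end{equation}
The function $J_\gamma(Y)$ of \cite{B1,B2} is $\mathcal J_\gamma(-iY)$.

An invariant operator of order at most one has the form $P=\sum c(e_i)\nabla_{e_i}+V$. Here $(e_i)$ is an orthonormal basis of $\fp$, the map $c:\fp\to\End(E)$ is linear and $K$-equivariant, and $V\in\End(E)$ commutes with $K$.

\begin{thm}\label{Tfirst}
For such an operator,
\begin{multline}\label{eq:first}
\Tr^{[\gamma,\mu]}\left[Pe^{-t\cL}\right]=\frac{e^{-|a|^2/2t}}{(2\pi t)^{\ell/2}}\int_\cO\Bigg(\int_{\fk(\gamma)}\mathcal J_\gamma(iY)\\
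\Tr^E\left[\Big(\frac{c(a)}t+V\Big)\rho(k)e^{i\rho(Y)}\right]e^{-|Y|^2/2t-i\langle Y,\xi\rangle/t}\,dY\Bigg)d\mu(\xi).
\end{multline}
\end{thm}

\begin{proof}
For $\xi\in\cO$, we have
\[
p_t(a+\xi-iY)=(2\pi t)^{-\ell/2}e^{-(|a|^2+|Y|^2)/2t-i\langle Y,\xi\rangle/t}.
\]
If $c=0$, our formula follows from \eqref{eq:v}, \eqref{eq:main} and \eqref{eq:J}.

Assume now that $V=0$. By \eqref{eq:diff} and \eqref{eq:v}, there is a function $v_0$ such that
\begin{multline*}
\langle v(Y),\alpha\rangle=D_\gamma^{1/2}\mathcal J_\gamma(Y)\sum_{e_i\in\fp(\gamma)}\Tr^E\big[c(e_i)\rho(ke^Y)\big]\,d\alpha_0\big(j(Y)^{-1}e_i\big)\\
+v_0(Y)\alpha(0),
\end{multline*}
where the sum runs over an orthonormal basis of $\fp(\gamma)$. Applying $\theta$ to \eqref{eq:polar} replaces $\fn$ by $\theta\fn$ and $(w,y,Z)$ by $(-w,-y,-Z)$, and it fixes $\kappa$. Since $\sigma_P$ is odd, replacing $\fn$ by $\theta\fn$ changes $v_0$ into $-v_0$. Theorem \ref{Tmain} holds for both choices. Taking the average, we may discard $v_0$.

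For $\alpha(y)=p_t(a+\xi-y-iY)$, we have $d\alpha_0=\alpha(0)\langle a+\xi^\fp,\cdot\rangle/t$. As $[Y,a]=0$, the contribution of $a$ is the right-hand side of \eqref{eq:first}.

The contribution of $\xi^\fp$ is odd under $\xi\mapsto\theta\xi$, so it suffices to show that $\mu$ is $\theta$-invariant. If $\cO\ne\{0\}$, it contains an element $e$ of an $\mathfrak{sl}_2$-triple $(h,e,e')$ with $\theta e=-e'$ \cite[Chapter 9]{CM}. Since $-e'$ is conjugate to $e$ under $\mathrm{SL}_2(\R)$, we get $\theta\cO=\cO$. Then $\theta_*\mu$ is a positive multiple of $\mu$, and it equals $\mu$ because $\theta^2=1$.
\end{proof}

For $P=1$ and $\cO=\{0\}$, we recover the formulas of Bismut \cite{B1} and Liu \cite{Liu}.

\begin{exa}
Let $G=\mathrm{SL}_2(\R)$, with $X$ of curvature $-1$. Identify $\fk$ with $\R$ by the speed of rotation on $\fp$, and let $\rho(e^Y)=e^{imY}$, with $2m\in\mathbf Z$. Take $\gamma=1$. On the half cones $\pm\xi^\fk=|\xi^\fp|=\lambda>0$, take $d\mu_\pm=d\lambda\,d\varphi$, where $\varphi$ is the polar angle of $\xi^\fp$. Then \eqref{eq:first} gives
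\[
\Tr^{[1,\mu_\pm]}\left[e^{-t\cL}\right]=\frac1{\sqrt{2\pi t}}\left(\pi\pm i\int_0^\infty\frac{\sinh(mY)}{\sinh(Y/2)}\,e^{-Y^2/2t}\,dY\right).
\]
\end{exa}

\subsection{A vanishing theorem}\label{ss:van}

Assume that $c$ is a Clifford action, so that $c(e)^2=-|e|^2$, and let $D=\sum c(e_i)\nabla_{e_i}$. When $E$ is the product of the spinors by an irreducible representation, as in \cite{B2}, $D^2/2-\cL$ is a constant. Then \eqref{eq:first} evaluates the orbital integrals of $De^{-tD^2/2}$.

Let $\ft(\gamma)$ be a maximal abelian subalgebra of $\fk(\gamma)$, and put
\[
\fb(\gamma)=\{e\in\fp:\Ad(k)e=e,\ [e,\ft(\gamma)]=0\}.
\]

\begin{thm}\label{Tvan}
If $a=0$, or if $\dim\fb(\gamma)\ge2$, then $\Tr^{[\gamma,\mu]}[De^{-t\cL}]=0$ for every nilpotent orbit $\cO$.
\end{thm}

\begin{proof}
The case $a=0$ is clear from \eqref{eq:first}. In the other case, we use the argument of \cite{B2} to show that $\Tr^E[c(a)\rho(k)e^{i\rho(Y)}]$ vanishes. By conjugation, we may assume that $Y\in\ft(\gamma)$. Take a unit vector $e\in\fb(\gamma)$ orthogonal to $a$. Then $c(e)$ is invertible, it commutes with $\rho(k)e^{i\rho(Y)}$, and it anticommutes with $c(a)$. So the trace is equal to its opposite.
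\end{proof}

This extends the vanishing theorem of \cite{MS,B2} to all conjugacy classes, without any condition on dimension or orientation.

\subsection{General operators of Dirac type}\label{ss:pert}

Let $D$ be any invariant first order operator whose square has the principal symbol of the Laplacian. For instance, $D$ may contain torsion terms or a potential. Then $D^2/2=\cL+W$, where $W$ is invariant and of order at most one.

\begin{thm}\label{Tpert}
Let $W$ be an invariant operator of order at most one. For every invariant differential operator $P$,
\[
\Tr^{[\gamma,\mu]}\left[Pe^{-t(\cL+W)}\right]=\sum_{n\ge0}\frac{(-t)^n}{n!}\,\Tr^{[\gamma,\mu]}\left[PW^ne^{-t\cL}\right].
\]
The series converges absolutely, and each term is given by \eqref{eq:main}.
\end{thm}

\begin{proof}
Since $W$ commutes with $\cL$, the Duhamel expansion of $e^{-t(\cL+W)}$ is $\sum(-t)^nW^ne^{-t\cL}/n!$. The norm $\|T\|_N=\int|\tau_T(Z)|e^{N|Z|}dx$ is submultiplicative. The Gaussian bounds for the heat kernel and its gradient give $\|We^{-s\cL}\|_N\le Cs^{-1/2}$ for $0<s\le t$. For $n\ge1$, write
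\[
PW^ne^{-t\cL}=Pe^{-t\cL/2}\big(We^{-t\cL/2n}\big)^n.
\]
We get $\sup\|g\|^N|f_{PW^ne^{-t\cL}}(g)|\le C^{n+1}n^{n/2}$. The theorem now follows from the bound in Proposition \ref{Pdesc}.
\end{proof}

\section{Regular orbital integrals and the wave equation}\label{sec:reg}

In this section, we compute the regular orbital integrals of
\[
f_t=f_{Pe^{-t\cL}}
\]
on $G$, and those of $v_t$ on $\fl$. We introduce these integrals in Subsection \ref{ss:cartan}, and their differential equations in Subsection \ref{ss:rad}. We extend them to distributions in Subsection \ref{ss:dist}, and we solve the equations in Subsection \ref{ss:ell}.

\subsection{Orbital integrals along a Cartan subalgebra}\label{ss:cartan}

Let $\fh=\fb\oplus\ft$ be a $\theta$-stable Cartan subalgebra of $\fl$, with $\fb\subset\fp$ and $\ft\subset\fk$. It contains $a$, so it is also a Cartan subalgebra of $\ker(1-\Ad(k))$. Let $Z_\fh=\exp\fh$. For $H\in\fh$, put
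\[
D(H)=\det\big(1-\Ad(ke^H)\big)|_{\fh^\perp},\qquad\pi(H)=\big|\det\ad(H)|_{\fl\ominus\fh}\big|^{1/2}.
\]
Where these do not vanish, set
\begin{align*}
If(H)&=|D(H)|^{1/2}\int_{G^0/Z_\fh}f(gke^Hg^{-1})\,d\dot g,\\
\wI\phi(H)&=\pi(H)\int_{L/Z_\fh}\phi(\Ad(g)H)\,d\dot g.
\end{align*}
We take $f$ and $\phi$ invariant under $K^0$ and $L\cap K$ respectively. By \eqref{eq:desc},
\begin{equation}\label{eq:ISf}
If=\wI(Sf)\quad\text{at the points of $\cU\cup(a+\cU)$ where $D(H)\neq0$.}
\end{equation}

Let $\fm\subset\fz_0$ be the centralizer of $\fb$ in $\fg$, and let $M$ be the corresponding connected group. Fix $Y_0\in\ft$ in the interior of $\cU$, such that $\ad(Y_0)$ is invertible on $(\fm\cap\fl)\ominus\fh$. Let $U\subset\ft$ be a sufficiently small ball centred at $Y_0$.

Choose $b\in\fb$ with $\ker\ad(b)=\fm$. The centralizer of $\gamma'=e^b(ke^{Y_0})$ has Lie algebra $\fh$. We mark with a prime the objects of Section \ref{sec:v} attached to $\gamma'$. The computation in the proof of Proposition \ref{Pdesc} shows that for $H=y+Y\in\fb+U$,
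\begin{equation}\label{eq:G}
If(H)=\omega'(H-Y_0)\int_{\fn'\times\fq'_\fp}f\big(e^\nu e^wke^He^{-w}\big)\,r'(w)\,d\nu\,dw.
\end{equation}
The same computation in $\fl$ gives
\begin{equation}\label{eq:L}
\wI\phi(H)=\pi_\fm(Y)\int_{(\fn'\cap\fl)\times(\fq'_\fp\cap\fl)}\phi\big(\nu+\Ad(e^w)H\big)\,r''(w)\,d\nu\,dw.
\end{equation}
Here $\pi_\fm$ and $r''$ are the analogues of $\pi$ and $r'$ for $\fm\cap\fl$. On $U$, the function $\pi_\fm$ is a polynomial. We use \eqref{eq:G} and \eqref{eq:L} to define $If$ and $\wI\phi$ on all of $\fb+U$.

Let $g$ and $\xi$ be the arguments of $f$ and $\phi$ in these integrals. Uniformly for $Y\in U$, we have
\begin{equation}\label{eq:prop}
e^{|y|}\le\|g\|,\qquad|\nu|+e^{|w|}\le C\|g\|^C,\qquad|\xi^\fp|^2\ge|y|^2+c\big(|\nu|^2+|w|^2\big).
\end{equation}
Indeed, $\fb$ is a Euclidean factor of $Mx_0$, and $e^y$ acts on it by translation. With \eqref{eq:lip} and \eqref{eq:cat} below, this gives the first two inequalities. For the third, $\xi^\fp$ is the orthogonal sum of $\nu^\fp$, $y$ and $\sinh(\ad\,w)Y$, and $|\sinh(\ad\,w)Y|\ge|[w,Y]|\ge c|w|$.

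\subsection{The radial part of the Casimir}\label{ss:rad}

Let $\Delta^\fl$ and $\Delta^\fh$ be the constant coefficient Laplacians of $\fl$ and $\fh$ with respect to $B$. Thus $\Delta^\fh=\Delta_y-\Delta_Y$. The next result is due to Harish-Chandra, and to Bouaziz \cite{Bo} for nonconnected groups. We include a proof which covers our setting.

\begin{prop}\label{Prad}
Let $f$ be smooth with compact support, and let $\phi$ be smooth with $\xi^\fp$ bounded on its support. On $\fb+U$,
\begin{equation}\label{eq:rad}
I(\square f)=\Delta^\fh If,\qquad\wI(\Delta^\fl\phi)=\Delta^\fh\wI\phi.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:G}--\eqref{eq:prop}, both sides are smooth, so we may work where $D(H)\ne0$. There, the map $(g,H)\mapsto gke^Hg^{-1}$ is a local diffeomorphism on $G^0/Z_\fh\times\fh$. It pulls back the bi-invariant metric $B$ to the orthogonal sum of $B|_\fh$ and of an invariant metric on $G^0/Z_\fh$ with volume proportional to $|D(H)|d\dot g$. The Laplacian $\sum e_i^*e_i$ is therefore the sum of a Laplacian along $G^0/Z_\fh$, which disappears on integration, and of
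\[
|D|^{-1/2}\Delta^\fh|D|^{1/2}-|D|^{-1/2}\big(\Delta^\fh|D|^{1/2}\big).
\]
For the first identity, it remains to show that $\Delta^\fh|D|^{1/2}=B^*(\varrho,\varrho)|D|^{1/2}$.

Let $\widetilde\fh$ be the centralizer of $\fh$ in $\fg_\C$. It is reductive, and $\Ad(k)$ fixes no nonzero vector of its derived algebra. A semisimple automorphism of a nonzero semisimple Lie algebra always has nonzero fixed vectors \cite{BM}. So $\widetilde\fh$ is a Cartan subalgebra. A generic element of $\fb\oplus i\ft$ defines a $k$-stable positive root system. Let $\mathfrak u$ be the sum of the positive root spaces. Then $D(H)$ is a constant multiple of the square of
\[
A(H)=e^{\varrho(H)}\det\big(1-\Ad(ke^H)\big)|_{\mathfrak u^*}.
\]
This determinant is the alternating trace of $ke^H$ on $H^\bullet(\mathfrak u,\C)$. By Kostant's theorem \cite{Ko}, this space is the direct sum of lines of weights $\mathsf w\varrho-\varrho$, where $\mathsf w$ runs through the Weyl group. Only the lines preserved by $k$ contribute. So $A$ is a linear combination of the $e^{\mathsf w\varrho}$ for which $\mathsf w\varrho$ is fixed by $k$. Such a form vanishes on the orthogonal of $\fh$ in $\widetilde\fh$, so its restriction to $\fh$ has square norm $B^*(\varrho,\varrho)$. This proves the first identity.

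The second follows in the same way, because the product of the positive roots of $(\fl,\fh)$ is harmonic.
\end{proof}

\subsection{Orbital integrals of distributions}\label{ss:dist}

Let $\mathcal F$ be the space of generalized functions \eqref{eq:fT} for which $\tau$ is an equivariant distribution with compact support. Let $\widetilde{\mathcal F}$ be the space of $(L\cap K)$-invariant polynomials on $\fk(\gamma)$ with values in the compactly supported distributions on $\fp(\gamma)$.

\begin{prop}\label{Pext}
The maps $I$ and $\wI$ extend continuously to $\mathcal F$ and $\widetilde{\mathcal F}$. Their values are distributions on $\fb+U$ on whose support $y$ is bounded, and \eqref{eq:rad} still holds.
\end{prop}

\begin{proof}
In \eqref{eq:G}, we may replace the integration in $e^w$ by an integration over $m\in M/Z_\fh$. The map $(m,H)\mapsto mke^Hm^{-1}\in Mk$ is a local diffeomorphism for $H\in\fb+U$. Hence
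\[
(\nu,m,H)\mapsto e^\nu mke^Hm^{-1}x_0\in X
\]
is a submersion. By \eqref{eq:prop}, it is proper when $Y$ stays in a compact subset of $U$. Let $\alpha$ be a smooth function on $\fb+U$ with compact support in $Y$. Integration along the fibres gives
\[
\int\alpha\,If=\int_\fp\Tr^E[\tau\,\Theta_\alpha]\,dx,
\]
where $\Theta_\alpha:\fp\to\End(E)$ is smooth and depends continuously on $\alpha$. This formula defines the extension. The statement on supports follows from \eqref{eq:prop}, and \eqref{eq:rad} extends by regularizing $\tau$.

For $\wI$, we argue in the same way with the submersion $(\nu,m,H)\mapsto(\nu+\Ad(m)H)^\fp$.
\end{proof}

Let $\cV_U$ be the space of finite sums $R=\sum R_\beta(Y)\partial^\beta\delta_0(y)$, with $y\in\fb$, whose coefficients are holomorphic and of exponential growth on $U+i\ft$.

We now define $\wI v$ for every $v\in\cV$. For fixed $Y\in U$, put $z=(\nu,w,y)$ and $\xi=\nu+\Ad(e^w)(y+Y)$ as in \eqref{eq:L}. The map $z\mapsto\xi^\fp$ has the invertible differential $\nu^\fp+[w,Y]+y$ at $0$. We view $z$ and $\xi^\fk$ as functions of $\xi^\fp$, and we set
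\begin{equation}\label{eq:Iv}
\langle\wI v(Y),\alpha\rangle=\pi_\fm(Y)\sum_\beta\Big\langle\partial^\beta\delta_0,\ v_\beta(\xi^\fk)\,r''(w)\,\alpha(y)\Big|\det\frac{\partial z}{\partial\xi^\fp}\Big|\Big\rangle.
\end{equation}
When the $v_\beta$ are polynomials, this agrees with Proposition \ref{Pext}. The coefficients of $\wI v$ are sums of derivatives of the $v_\beta$ at $Y$, multiplied by rational functions of $Y$. The denominators are products of roots of $(\fm\cap\fl,\fh)$, and these are bounded away from $0$ on $U+i\ft$. Therefore $\wI v\in\cV_U$.

\begin{prop}\label{Pcauchy}
If $v$ is attached to $P$ by Definition \ref{Dv}, then $If_P=\wI v$.
\end{prop}

\begin{proof}
See Subsection \ref{ss:est3}.
\end{proof}

\subsection{An elliptic equation}\label{ss:ell}

Let $p_t^\fh$ be the analogue of $p_t$ for $\fh$. For $R\in\cV_U$ and $y+Y\in\fb+U$, put
\begin{equation}\label{eq:Rt}
R_t(y+Y)=\int_\ft\big\langle R(Y+i\eta),\,p_t^\fh(y-\cdot-i\eta)\big\rangle\,d\eta.
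\end{equation}

The following lemma is the heart of the proof.

\begin{lem}\label{Lwave}
Let $(\mathsf W_s)_{s\in\R}$ be a smooth family of distributions on $\fb+U$, on whose supports $y$ is bounded locally uniformly in $s$. Assume that
\[
\partial_s^2\mathsf W_s=\Delta^\fh\mathsf W_s,\qquad\mathsf W_0=R\in\cV_U,\qquad\partial_s\mathsf W_s|_{s=0}=0.
\]
Then
\begin{equation}\label{eq:wave}
\mathsf W_s(y+Y)=\Big[\cos\big(s\sqrt{-\Delta_y-\Delta_\eta}\big)\,R(y+Y+i\eta)\Big]_{\eta=0}.
\end{equation}
\end{lem}

\begin{proof}
Take the Fourier transform in $y$ at a fixed $\lambda\in\fb^*$. The transform of $\mathsf W$ is a distribution on $\R\times U$ which is annihilated by
\begin{equation}\label{eq:ell}
\partial_s^2+\Delta_Y+|\lambda|^2.
\end{equation}
The transform of the right-hand side of \eqref{eq:wave} is
\[
\Big[\cos\big(s\sqrt{|\lambda|^2-\Delta_\eta}\big)\,\widehat R(\lambda,Y+i\eta)\Big]_{\eta=0}.
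\]
By finite propagation speed, this is a smooth function on $\R\times U$. Since $\widehat R$ is holomorphic, $\Delta_\eta=-\Delta_Y$ on it. So this function is also annihilated by \eqref{eq:ell}, and it has the same Cauchy data at $s=0$.

The operator \eqref{eq:ell} is elliptic with constant coefficients. The difference of the two solutions is therefore real analytic on $\R\times U$. By the equation, it vanishes to infinite order along $s=0$. Hence it vanishes identically.
\end{proof}

\begin{thm}\label{Treg}
On $\fb+U$, we have
\begin{equation}\label{eq:reg1}
If_t=(If_P)_t.
\end{equation}
If $v$ is any element of $\cV$, and if $H\in\fb+U$ is regular in $\fl$, then
\begin{equation}\label{eq:reg2}
\wI v_t(H)=(\wI v)_t(H).
\end{equation}
\end{thm}

\begin{proof}
By Propositions \ref{Pext} and \ref{Pcauchy}, Lemma \ref{Lwave} applies to $\mathsf W_s=If_{P\cos(s\sqrt{2\cL})}$. Integrate \eqref{eq:wave} against an even function $\psi\in C_c^\infty(\R)$. With $\Phi$ as in \eqref{eq:Phi} and $R=If_P$, we get
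\[
If_{P\Phi(\cL)}(y+Y)=\Big[\Phi\big(-(\Delta_y+\Delta_\eta)/2\big)R(y+Y+i\eta)\Big]_{\eta=0}.
\]
The left-hand side is continuous in $\Phi\in\mathcal A$ by \eqref{eq:prop}. So is the right-hand side, because $R$ has exponential growth. Letting $\Phi$ tend to $e^{-t\lambda}$, we obtain \eqref{eq:reg1}.

Next, let $v\in\cV$ have polynomial coefficients. The wave operator $\cos(s\sqrt{-\Delta})$ of $\fl_i$ preserves polynomial dependence on $\fk(\gamma)$. It therefore acts on $\widetilde{\mathcal F}$, and on this space $\Delta=\Delta^\fl$. So Lemma \ref{Lwave} applies to $\mathsf W_s=\wI(\cos(s\sqrt{-\Delta})v)$. For $\Phi\in\mathcal A$, the function $\Phi(-\Delta/2)v$ is a polynomial in $\xi^\fk$ of bounded degree, whose coefficients decay faster than any exponential in $\xi^\fp$. By \eqref{eq:prop}, the same limit as before gives \eqref{eq:reg2}.

For a general $v$, choose $\epsilon'<\epsilon$ such that $\overline U\subset\{|Y|<\epsilon'\}$, and consider the norm
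\[
\sum_\beta\sup_{Y\in\mathcal T_{\epsilon'}}|v_\beta(Y)|\,e^{-|Y|^2/4t}.
\]
On elements of bounded order, both sides of \eqref{eq:reg2} are continuous for this norm. For the left-hand side, this follows from Cauchy's inequalities, from \eqref{eq:vt2}, and from the fact that the invariant measure on the orbit of $H$ is tempered \cite{HC1}. For the right-hand side, it follows from Cauchy's inequalities, \eqref{eq:Iv} and \eqref{eq:Rt}.

It remains to approximate each $v_\beta$ by polynomials in this norm. We can then average over $L\cap K$. First, $v_\beta(Y)e^{-B(Y,Y)/n}$ tends to $v_\beta$ as $n\to\infty$. This function has Gaussian decay on $\mathcal T_\epsilon$. By Fourier inversion and a shift of contour, it can be written as
\[
\int_{\fk(\gamma)}\varphi(\lambda)\,e^{\langle\lambda,Y\rangle}\,d\lambda,\qquad|\varphi(\lambda)|\le Ce^{-\epsilon''|\lambda|},\quad\epsilon'<\epsilon''<\epsilon,
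\]
where $\langle\lambda,Y\rangle$ is complex linear in $Y$. The norm of $e^{\langle\lambda,Y\rangle}$ is at most $e^{\epsilon'|\lambda|}$, so the integral converges in norm. Finally, the Taylor series of each $e^{\langle\lambda,Y\rangle}$ converges in norm. This proves \eqref{eq:reg2} in general.
\end{proof}

\section{A proof of Theorem \ref{Tmain}}\label{sec:proof}

We now pass from regular orbits to nilpotent orbits. Subsection \ref{ss:dens} recalls the density argument. We treat the heat kernel in Subsection \ref{ss:heat}, and general functions of $\cL$ in Subsection \ref{ss:gen}.

\subsection{Density of regular orbital integrals}\label{ss:dens}

We use the following form of Harish-Chandra's regularity theorem, for which we refer to \cite{HC1,HC2} and \cite[Part I]{V}. Let $\mu'$ be an invariant measure on a regular semisimple or nilpotent orbit in $\fl$. Then $\mu'$ is tempered, and its Fourier transform on $\fl$ is an invariant locally integrable function $\Theta$. On each Cartan subalgebra, $\pi\Theta$ is polynomially bounded. Moreover, the invariant function equal to $\pi^{-1}$ on each Cartan subalgebra is locally integrable on $\fl$. Being homogeneous, it is tempered.

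\begin{lem}\label{Ldens}
If all the regular semisimple orbital integrals of $\phi\in\cS(\fl)$ vanish, then $\int\phi\,d\mu=0$.
\end{lem}

\begin{proof}
By Weyl's integration formula, $\int\phi\,\Theta=0$ for every $\Theta$ as above. Taking $\mu'$ regular, we see that the regular orbital integrals of the Fourier transform of $\phi$ vanish. The same then holds for the inverse Fourier transform $\check\phi$. Let $\Theta$ now be the Fourier transform of $\mu$. Applying Weyl's formula to $\check\phi$, we get $\int\phi\,d\mu=\int\check\phi\,\Theta=0$.
\end{proof}

\subsection{The heat kernel}\label{ss:heat}

Put
\[
\phi(\xi)=\chi(\xi)\big(Sf_t-v_t\big)(a+\xi).
\]
By Proposition \ref{Pest} (3) and by \eqref{eq:schw}, $\phi\in\cS(\fl)$.

Let $H$ be a regular semisimple element in the interior of $\cU$. After conjugation, it lies in a $\theta$-stable Cartan subalgebra $\fh$. Its component $Y_0=H^\fk$ satisfies the conditions of Subsection \ref{ss:cartan}. By \eqref{eq:ISf}, \eqref{eq:reg1}, Proposition \ref{Pcauchy} and \eqref{eq:reg2}, at the point $a+H$ we have
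\[
\wI(Sf_t)=If_t=(If_P)_t=(\wI v)_t=\wI v_t.
\]
Since $\chi$ is invariant and $a$ is central in $\fl$, all the regular orbital integrals of $\phi$ vanish. By Lemma \ref{Ldens}, $\int\phi\,d\mu=0$. As $\chi=1$ on $\cO$, equation \eqref{eq:main} follows from \eqref{eq:desc2}.

\subsection{General functions of the Casimir}\label{ss:gen}

For $\xi\in\cO$ and $\zeta\in\fl_i$, we have $p_t(a+\xi-\zeta)=p_t(a-\zeta)e^{B(\xi,\zeta)/t}$. By \eqref{eq:hom},
\[
\int_\cO v_t(a+\xi)\,d\mu(\xi)=t^d\left[e^{t\Delta/2}(\widehat\mu\,v)\right](a).
\]
So \eqref{eq:main2} holds for $\Phi(\lambda)=e^{-t\lambda}$.

The difference $\Lambda$ of the two sides of \eqref{eq:main2} is a continuous linear form in the function $\psi$ of \eqref{eq:Phi}, and it vanishes on all the Gaussians. By differentiation in $t$, it vanishes on the $s^{2n}e^{-s^2}$. By summing a Taylor series, it vanishes on $\cos(\lambda s)e^{-s^2}$ for every $\lambda$. Thus the even distribution $e^{-s^2}\Lambda$ has zero Fourier transform. So $\Lambda$ vanishes on compactly supported functions, and these are dense. This proves Theorem \ref{Tmain}. \qed

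\section{Estimates on the descent map}\label{sec:est}

In this last section, we prove Propositions \ref{Pest}, \ref{Phol} and \ref{Pcauchy}, in this order. None of these proofs uses Theorem \ref{Treg} or Theorem \ref{Tmain}.

\subsection{A proof of Proposition \ref{Pest}}\label{ss:est1}

We use two standard facts. The map $e^\nu x\mapsto x$ from $X$ to $Z_0x_0$ does not increase distances. So for $m\in Z_0k$,
\begin{equation}\label{eq:lip}
\|m\|\le\|e^\nu m\|,\qquad\|e^\nu\|\le\|e^\nu m\|^2,\qquad|\nu|\le C\|e^\nu m\|^C.
\end{equation}
Also, the exponential map of $X$ does not decrease distances. So for $w\in\fq_\fp$,
\begin{equation}\label{eq:cat}
\log\|e^wke^{-w}\|\ge|w-\Ad(k)w|\ge c|w|.
\end{equation}

Put $m=e^wke^\xi e^{-w}$ and $\eta=\Ad(e^w)\xi$. Since $e^{\lambda a}$ commutes with $m$, by \eqref{eq:lip} it suffices for (1) to bound $e^{|w|}$ and $|\xi|$ by $C\|m\|^C$.

We have $m=(e^wke^{-w})e^\eta$, and the two factors commute. If $\epsilon_1$ is small, the spectrum of $\Ad(m)$ lies in fixed disjoint discs around the eigenvalues $\lambda_j$ of $\Ad(k)$. Moreover,
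\begin{equation}\label{eq:log}
\ad(\eta)=\mathsf h(\Ad(m)),\qquad\text{where }\mathsf h(z)=\log(z/\lambda_j)\text{ near }\lambda_j.
\end{equation}
By Cauchy's formula and Cramer's rule, a holomorphic function of a matrix whose spectrum stays in a fixed compact set is polynomially bounded in terms of that matrix. The same is true of its derivatives. The central component of $\eta$ is bounded. So \eqref{eq:log} gives $|\eta|\le C\|m\|^C$. The same principle, applied to $e^{\pm\ad\,\eta}$, gives $\|e^{-\eta}\|\le C\|m\|^C$. By \eqref{eq:cat}, $e^{|w|}\le C\|m\|^C$. Finally $|\xi|\le e^{C|w|}|\eta|$. This proves (1).

Assume that $\Psi(\nu,w,\xi)\in K$. By \eqref{eq:lip}, $\nu=0$ and $m\in K$. By \eqref{eq:log}, $\ad(\eta)$ is antisymmetric. So $\eta^\fp$ is central in $\fg$. It is then the central component of $\xi^\fp$, and so it is fixed by $k$. The projection of $mx_0=x_0$ on the Euclidean factor of $X$ is the sum of $\eta^\fp$ and of a vector in the range of $1-\Ad(k)$. These two vectors are orthogonal, so $\eta^\fp=0$. Then $e^wke^{-w}\in K$. By \eqref{eq:cat}, $w=0$, and so $\xi=\eta\in\fk$. This proves (2).

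The derivative of $f(\Psi)$ in the direction $\dot\xi$ is the left-invariant derivative of $f$ along $\Ad(e^w)j(-\xi)\dot\xi$. By the principle above, $j(-\xi)$, $\omega(a+\xi)$ and all their derivatives are polynomially bounded on $\cU$. The derivatives of $\chi$ are also polynomially bounded. So (3) follows from (1). \qed

\subsection{A proof of Proposition \ref{Phol}}\label{ss:est2}

Invariance under $L\cap K$ is clear from \eqref{eq:v}. Let $\mathcal E$ be the algebra of entire functions of exponential type on $\fk(\gamma)_\C$. We have
\[
\Psi(\nu,w,y+Y)(ke^Y)^{-1}=e^\nu e^w\big(e^{y+Y}e^{-Y}\big)e^{-\Ad(ke^Y)w}.
\]
The path $g_s=e^{s(y+Y)}e^{-sY}$ solves $g_s^{-1}\dot g_s=e^{s\,\ad\,Y}y$. So the Taylor coefficients in $z$ of the logarithm of the above product lie in $\mathcal E$. Near $z=0$, write this product as $e^Ze^{Y_1}$, with $Y_1\in\fk$. Then $\kappa=e^{Y_1}ke^Y$. It follows that the Taylor coefficients in $z$ of $Z$, $\rho(\kappa)$ and $\Jac$ lie in $\mathcal E$. So do those of $\omega^2(y+Y)$.

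By the inverse function theorem, each $v_\beta$ is therefore a polynomial in $\omega(Y)^{\pm1}$ and $\Jac(0,Y)^{-1}$, with coefficients in $\mathcal E$.

For $Y\in\mathcal T_\epsilon$, the operator $\ad(Y)$ is the sum of a Hermitian operator and of an operator of norm at most $C\epsilon$. So its eigenvalues lie in the strip $|\mathrm{Im}\,\lambda|\le C\epsilon$. It commutes with $\Ad(k)$, which does not have the eigenvalue $1$ on $\fq$. For $\epsilon$ small, the eigenvalues of $1-\Ad(k)e^{\ad\,Y}$ on $\fq_\C$ are thus bounded away from $0$. Those of $j(Y)$ have modulus at least $c(1+|Y|)^{-1}$. Hence $\omega^2(Y)$ and $\Jac(0,Y)$ have modulus at least $c(1+|Y|)^{-C}$ on $\mathcal T_\epsilon$. Since this tube is convex, $\omega$ extends to it holomorphically. The proposition follows. \qed

\subsection{A proof of Proposition \ref{Pcauchy}}\label{ss:est3}

Let $\varphi$ be a smooth radial function on $\fp$, with integral $1$, supported in the unit ball. Put $\varphi_n(Z)=n^{\dim\fp}\varphi(nZ)$. Define $\tau_n$ by
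\[
\int\tau_n\,s\,dx=\int\varphi_n(Z)\,\sigma_P(\partial_Z)s(Z)\,dZ,\qquad s\in C^\infty(\fp,E).
\]
Let $u_n$ be the corresponding function \eqref{eq:fT}. It is smooth, and $u_n\to f_P$ in $\mathcal F$. By Proposition \ref{Pest} (1), (2), and by \eqref{eq:diff}, for large $n$ the integral defining $Su_n(y+Y)$ on $\cU$ involves only the region $|z|\le C/n$.

Let $y\mapsto Y(y)\in\fk(\gamma)$ be smooth, with $Y(0)$ in the interior of $\cU$. We claim that for every smooth function $\alpha$,
\begin{equation}\label{eq:lim}
\int Su_n\big(y+Y(y)\big)\,\alpha(y)\,dy\longrightarrow\sum_\beta\big\langle\partial^\beta\delta_0,\ v_\beta(Y(\cdot))\,\alpha\big\rangle.
\end{equation}

If $Y$ is constant, make the change of variables $z\mapsto Z$. The left-hand side becomes the integral against $\varphi_n$ of the smooth function of $(Z,Y)$ whose value at $Z=0$ is \eqref{eq:v}. So \eqref{eq:lim} holds for constant $Y$, together with all derivatives in $Y$, locally uniformly.

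In general, expand both sides by Taylor's formula in $Y(y)-Y(0)=O(|y|)$. The terms of the expansion converge by the previous case. To control the remainder, note that $Z=0$ when $z=0$, for every $Y$. So all the derivatives of $Z$ in $Y$ are $O(1/n)$ on the region considered, while each derivative of $\tau_n$ costs a factor $n$. It follows that every derivative of $Su_n$ in $Y$ is $O(n^{N})$, with $N$ independent of the order of the derivative. The remainder of order $N'$ is then $O(n^{N-N'})$. Taking $N'$ large, we get \eqref{eq:lim}.

Now apply \eqref{eq:lim} to $\gamma'$, with $Y$ constant. By \eqref{eq:G}, the functions $Iu_n$ converge, for each $Y\in U$ and locally uniformly in $Y$, to the distribution $v'(Y-Y_0)$ on $\fb$. By Proposition \ref{Pext}, this limit is $If_P$.

On the other hand, by \eqref{eq:ISf} and by continuity, $Iu_n=\wI(Su_n)$ on $\fb+U$ near $y=0$. By \eqref{eq:prop}, the supports shrink to $y=0$. Fix $Y\in U$, pair \eqref{eq:L} with a test function of $y$, and take $\xi^\fp$ as the variable of integration. We obtain an integral of the form \eqref{eq:lim}, in which $Y(\cdot)$ is the function $\xi^\fp\mapsto\xi^\fk$. Its limit is \eqref{eq:Iv}. Hence $If_P=\wI v$. \qed

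\begin{thebibliography}{CGT}

\bibitem[Ba]{Ba} D. Barbasch, \emph{Fourier inversion for unipotent invariant integrals}, Trans. Amer. Math. Soc. 249 (1979), 51--83.

\bibitem[B1]{B1} J.-M. Bismut, \emph{Hypoelliptic Laplacian and orbital integrals}, Annals of Mathematics Studies 177, Princeton University Press, 2011.

\bibitem[B2]{B2} J.-M. Bismut, \emph{Eta invariants and the hypoelliptic Laplacian}, J. Eur. Math. Soc. 21 (2019); arXiv:1603.05103.

\bibitem[BS]{BS} J.-M. Bismut and S. Shen, \emph{Geometric orbital integrals and the center of the enveloping algebra}, Compos. Math. 158 (2022); arXiv:1910.11731.

\bibitem[BM]{BM} A. Borel and G. D. Mostow, \emph{On semi-simple automorphisms of Lie algebras}, Ann. of Math. 61 (1955), 389--405.

\bibitem[Bo]{Bo} A. Bouaziz, \emph{Sur les caract\`eres des groupes de Lie r\'eductifs non connexes}, J. Funct. Anal. 70 (1987), 1--79.

\bibitem[CGT]{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982), 15--53.

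\bibitem[CM]{CM} D. H. Collingwood and W. M. McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[FJ]{FJ} M. Flensted-Jensen, \emph{Spherical functions on a real semisimple Lie group. A method of reduction to the complex case}, J. Funct. Anal. 30 (1978), 106--146.

\bibitem[HC1]{HC1} Harish-Chandra, \emph{Fourier transforms on a semisimple Lie algebra I}, Amer. J. Math. 79 (1957), 193--257.

\bibitem[HC2]{HC2} Harish-Chandra, \emph{Invariant eigendistributions on a semisimple Lie algebra}, Publ. Math. IH\'ES 27 (1965), 5--54.

\bibitem[He]{He} R. A. Herb, \emph{Discrete series characters and Fourier inversion on semisimple real Lie groups}, Trans. Amer. Math. Soc. 277 (1983), 241--262.

\bibitem[Ko]{Ko} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961), 329--387.

\bibitem[Li]{Li} Y. Li, \emph{Equivariant eta-invariants and symmetric spaces}, arXiv:2612.01658.

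\bibitem[Liu]{Liu} B. Liu, \emph{Hypoelliptic Laplacian and twisted trace formula}, Ann. Inst. Fourier 73 (2023); arXiv:1910.11382.

\bibitem[Mi]{Mi} J. J. Millson, \emph{Closed geodesics and the $\eta$-invariant}, Ann. of Math. 108 (1978), 1--39.

\bibitem[MS]{MS} H. Moscovici and R. J. Stanton, \emph{Eta invariants of Dirac operators on locally symmetric manifolds}, Invent. Math. 95 (1989), 629--666.

\bibitem[R]{R} R. Ranga Rao, \emph{Orbital integrals in reductive groups}, Ann. of Math. 96 (1972), 505--510.

\bibitem[V]{V} V. S. Varadarajan, \emph{Harmonic analysis on real reductive groups}, Lecture Notes in Mathematics 576, Springer, 1977.

\end{thebibliography}

\end{document}
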